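\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathbf s}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Optimal rigidity for polynomials]{Raney distributions and optimal rigidity for polynomials in random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fuss-Catalan distributions, and several other Raney distributions, are limiting spectral distributions of polynomials in random matrices. We show that for every self-adjoint polynomial in independent $N\times N$ Wigner or i.i.d.\ matrices with subgaussian entries, the number of eigenvalues in any interval differs from its limiting prediction by $O(\log N)$. This order is optimal. No hypothesis is made on the polynomial or on the interval, so hard edges and all other singular points are included. The implied constant does not depend on the coefficients, and the same result holds for rational functions. The proof follows a random characteristic along the principal minors of a suitably normalized linearization. As an application, for an arbitrary non-Hermitian polynomial in matrices whose complex entries have bounded densities, the Brown measure is shown to describe the eigenvalues on all scales, with error $O(\log^2N)$.
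\end{abstract}

\maketitle

\section{Introduction}
For $p>1$ and $0<r\le p$, the Raney numbers
\[
R_{p,r}(k)=\frac{r}{pk+r}\binom{pk+r}{k},\qquad k=0,1,2,\dots,
\]
are the moments of a probability density $W_{p,r}$ on the half line \cite{Ml}. The choice $p=s+1$, $r=1$ gives the Fuss-Catalan distribution. It describes the squared singular values of a product of $s$ large square matrices with independent entries, and also of the $s$-th power of one such matrix \cite{AGT}. Forrester and Liu \cite{FL} found a trigonometric parameterization of $W_{p,r}$, and deduced from it that
\begin{equation}\label{hard}
W_{p,r}(x)\sim\frac1\pi\sin\frac{\pi r}{p}\;x^{-1+r/p},\qquad x\to0^+,\quad r<p.
\end{equation}
They gave further random matrix realizations, involving sources and inverses, and related the limiting densities to characteristic polynomials. They also pointed out that predictions based on \eqref{hard} rely on the global density matching the microscopic one. This raises the question of how few eigenvalues an interval may contain before the global density ceases to count them correctly.

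The natural setting for the question is that of a self-adjoint non-commutative polynomial $f$, evaluated at independent $N\times N$ Wigner matrices $X=(X_1,\dots,X_d)$. The empirical distribution of the eigenvalues $\lambda_j$ of $f(X)$ converges to the law $\mu_f$ of the same polynomial in free semicircular elements (see e.g.~\cite{AGZ}). The quantity to be estimated is
\[
\mathcal D_N(f)=\sup_{E\in\mathbb R}\Big|\#\{j:\lambda_j\le E\}-N\mu_f((-\infty,E])\Big|.
\]

For a single Wigner matrix this is well understood. Erd\H os, Yau and Yin \cite{EYY} proved $\mathcal D_N\le N^{o(1)}$, and this was later sharpened to $O(\log N)$ \cite{CMS,BLZ}. For the Gaussian unitary ensemble $\mathcal D_N/\log N\to1/\pi$ in probability \cite{CFLW}. For polynomials, Anderson \cite{An} treated the anticommutator. Erd\H os, Kr\"uger and Nemish \cite{EKN} obtained a bulk local law with a loss of $N^\epsilon$, assuming that an associated matrix Dyson equation has a bounded and stable solution. Regular edges of quadratic polynomials were treated in \cite{FKN}. Very recently Guionnet, Huang and Wang \cite{GHW} proved bulk universality for non-composite polynomials outside a finite set of energies. These results all exclude points at which stability fails, and hard edges such as \eqref{hard} are of this kind. The general bounds which are uniform in the energy save only a small power of $N$, depending on the degree \cite{BM}.

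We will show in this work that for every self-adjoint polynomial $f$ and all $\ell\ge\log N$,
\begin{equation}\label{main}
\PP\big(\mathcal D_N(f)>C\ell\big)\le Ce^{-\ell}.
\end{equation}
The entries may be real or complex, discrete or continuous. The constant $C$ depends only on $d$, the degree of $f$ and the subgaussian norm of the entries. Matrix valued polynomials and rational functions are also covered. The precise statement is Theorem \ref{T1}.

No stability analysis of the Dyson equation enters the proof. The counting function is the inertia of a linear pencil, and inertia is unchanged by congruence. We use this freedom to choose a matrix valued spectral parameter which resolves the same number of eigenvalues in every direction. We then reveal the matrices one row at a time, moving the spectral parameter so that the drift cancels. Several ingredients have precedents. The choice of the parameter is in the spirit of operator scaling \cite{Gu}, and we use the balanced polar decomposition of Ajanki, Erd\H os and Kr\"uger \cite{AEK}. Characteristics were applied to rigidity by Huang and Landon \cite{HL}, and random characteristics were used by von Soosten and Warzel \cite{SW}, in both cases for a scalar parameter in continuous time. Adjusting a spectral parameter after each low rank update is familiar from the barrier method \cite{BSS}.

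The paper proceeds as follows. Section \ref{S2} gives the normalization of the pencil, and Section \ref{S3} derives \eqref{main}. In Section \ref{S4} we return to the realizations of the Raney distributions, and find that \eqref{hard} locates the $j$-th smallest eigenvalue as soon as $j\gg\log N$. Section \ref{S5} concerns polynomials which are not self-adjoint. Convergence of their eigenvalues to the Brown measure was proved for quadratic polynomials in Ginibre matrices in \cite{CGH}, and in general only recently \cite{Ha1,Ha2,CKMYZ}. Local laws are known for particular models, such as a single matrix \cite{BYY} and products \cite{Ne}. For complex entries with bounded densities we obtain a local law for every polynomial, at every point of the plane (Theorem \ref{T2}).

\section{Normalization of a linear pencil}\label{S2}
Let $N\ge2$, let $X_1,\dots,X_d$ be random $N\times N$ Hermitian matrices, and write
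\[
\xi_{ij}=\sqrt N\,\big(X_1(i,j),\dots,X_d(i,j)\big)^T\in\C^d .
\]
We assume throughout that the vectors $\xi_{ij}$, $i\le j$, are independent, and that
\begin{equation}\label{ass}
\E\xi_{ij}=0,\qquad \E e^{|\xi_{ij}|^2/\kappa^2}\le2,\qquad \E\xi_{ij}\xi_{ij}^*=I_d\ \ \text{for }i<j .
\end{equation}
Independent real or complex subgaussian Wigner matrices satisfy \eqref{ass}. So does the pair $(V+V^*)/\sqrt2$, $(V-V^*)/(i\sqrt2)$, when $V$ has independent centred subgaussian entries of variance $1/N$. Polynomials in such matrices $V$ and their adjoints are therefore included.

Let $\s=(\s_1,\dots,\s_d)$ be free standard semicircular elements, with trace $\tau$. For $n\times n$ matrices $A_0,\dots,A_d$, which are Hermitian until Section \ref{S5}, consider the pencil
\[
L(X)=A_0\otimes I+\sum_{k=1}^dA_k\otimes X_k ,
\]
and similarly $L(\s)$. Denote by $n_-(L(X))$ the number of negative eigenvalues of $L(X)$, and put $\nu_-(L)=(\tr\otimes\tau)\mathbf 1_{(-\infty,0)}(L(\s))$. Matrix traces are not normalized, and an $n\times n$ matrix $B$ is identified with $B\otimes I$. In Sections \ref{S2} and \ref{S3} the constants $C,c>0$ depend only on $n,d,\kappa$.

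If $\im B=(B-B^*)/2i$ is strictly negative, let $\ld B$ be the trace of the principal logarithm of $B$. Its differential is the trace of $B^{-1}dB$. By deforming $B$ to $-i$ one checks two rules. First, $\ld(h^*Bh)-\ld B$ is the trace of $\log h^*h$. Second, $\ld$ of a block matrix is the sum of $\ld$ of a diagonal block and $\ld$ of its Schur complement.

For an $n\times n$ matrix $Z$ with $\im Z>0$, set
\[
M(Z)=(\mathrm{id}\otimes\tau)\Big(\sum_{k\ge1}A_k\otimes\s_k-Z\Big)^{-1},\qquad
\varphi(Z)=\ld\Big(\sum_{k\ge1}A_k\otimes\s_k-Z\Big).
\]
It is well known \cite{HT} that $\im M>0$, and that $M$ satisfies the Dyson equation
\begin{equation}\label{MDE}
M^{-1}=-Z-S(M),\qquad S(B)=\sum_{k=1}^dA_kBA_k .
\end{equation}
Moreover
\begin{equation}\label{phi}
\varphi(Z)=\ld M^{-1}+\tfrac12\tr\big(MS(M)\big).
\end{equation}
Indeed both sides have differential $-\tr(M\,dZ)$, and their difference tends to zero for $Z=i\eta$, $\eta\to\infty$.

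We will take $Z=-A_0+iY$, with a matrix $Y>0$ still to be chosen. Suppose that
\begin{equation}\label{logint}
\varphi_0:=(\tr\otimes\tau)\log|L(\s)|>-\infty ,
\end{equation}
and let $0<t\le1/2$, $t'=3t/2$. Apply the inequality $\log|b-i|\ge(1-t')\log|b|$, valid for real $b$, to the operator $Y^{-1/2}L(\s)Y^{-1/2}$. Since the Fuglede-Kadison determinant is multiplicative, this gives
\[
\re\varphi(-A_0+iY)-t'\log\det Y\ge(1-t')\varphi_0 .
\]
The left hand side is thus a smooth function, bounded below, on the positive cone. The cone is complete in the metric $\|Y^{-1/2}dY\,Y^{-1/2}\|_{\HS}$, so by Ekeland's principle \cite{Ek} there are points where the gradient is arbitrarily small. With $P=\im M(-A_0+iY)$, the norm of the gradient is $\|Y^{1/2}PY^{1/2}-t'\|_{\HS}$. Hence we can choose $Y$ so that $tP^{-1}\le Y\le2tP^{-1}$.

These inequalities, as well as $n_-(L(X))$ and $\nu_-(L)$, are unchanged by a congruence
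\[
A_k\mapsto h^*A_kh\ \ (0\le k\le d),\qquad Y\mapsto h^*Yh,\qquad M\mapsto h^{-1}M(h^*)^{-1}.
\]
Let $P'=-\im M^{-1}=Y+S(P)$, so that $P=MP'M^*=M^*P'M$. Take $hh^*$ to be the positive solution of $(hh^*)P'(hh^*)=P$. After the congruence we have $P'=P$. It follows that $(M^*M)P(M^*M)=P$, that is, $(P^{1/2}M^*MP^{1/2})^2=P^2$. Therefore $M^*M=I$, and we have arrived at the following normal form.

\begin{proposition}\label{P1}
Assume \eqref{logint}, and let $0<t\le1/2$. After a congruence of $L$, there is a matrix $Y>0$ such that $M=M(-A_0+iY)$ is unitary and $P=\im M$ satisfies
\begin{equation}\label{normal}
P=Y+S(P),\qquad tP^{-1}\le Y\le2tP^{-1}.
\end{equation}
In particular $M$ commutes with $P$, and $tP^{-1}\le P\le I$.
\end{proposition}

\begin{remark}
For a scalar parameter, $M(-A_0+i\eta)$ may diverge as $\eta\to0$, with different powers of $\eta$ in different directions; see \cite{KR,Ka}. Proposition \ref{P1} absorbs this behaviour into the congruence, about which we need no information.
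\end{remark}

Some notation for norms is required. For $Q>0$ write $\|B\|_Q=\|Q^{-1/2}BQ^{-1/2}\|$, and note that this decreases when $Q$ increases. Write also
\[
\wt B=P^{-1/2}BP^{1/2}.
\]
Both $\|B\|$ and $\|\wt B\|$ are at most $\|B\|_P$, and $\wt M=M$. From $A_kPA_k\le P$ we get $\|\wt A_k\|\le1$ for $k\ge1$. Since $A_k$ is Hermitian and similar to $\wt A_k$, also $\|A_k\|\le1$. Consequently $S$ has norm at most $d$ with respect to each of $\|B\|$, $\|\wt B\|$, $\|B\|_P$ and $\|B\|_{P^{-1}}$.

\section{The eigenvalue counting function}\label{S3}
Fix $\ell\ge\log N$ and put
\[
t=\Lambda\ell/N ,
\]
where $\Lambda\ge2$ is a large constant to be chosen in terms of $n,d,\kappa$. Until then, the constants $C,c$ do not depend on $\Lambda$. For the time being we assume \eqref{logint} and $t\le1/2$, and we normalize $L$ as in Proposition \ref{P1}. From here on $M,P,Y$ denote the fixed matrices of that proposition.

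\subsection{A characteristic along the minors}
For $0\le m\le N$ let $\alpha_m=m/N$, and define
\[
Z_m^\circ=-M^{-1}-\alpha_mS(M),\qquad D_m=(1-\alpha_m)P+\alpha_mtP^{-1},\qquad \sigma_m=1-\alpha_m+\alpha_mt .
\]
By \eqref{MDE} and \eqref{normal}, $Z_N^\circ=-A_0+iY$ and $\im Z_m^\circ=(1-\alpha_m)P+\alpha_mY$. The matrices $D_m$ decrease with $m$, and
\begin{equation}\label{D}
D_m\le\im Z_m^\circ\le 2D_m,\qquad tP^{-1}\le D_m\le P,\qquad \sigma_mP\le D_m .
\end{equation}
Also $\sigma_m\ge\max(t,1-\alpha_m)$. An eigenvalue $w$ of $P$ gives an eigenvalue of $D_m$ which is at least $\frac12((1-\alpha_m)w+t/w)$. Since $\int_0^\infty(uw+t/w)^{-2}du=1/t$, we have
\begin{equation}\label{Dsum}
\sum_{m=0}^{N-1}\|D_m^{-1}\|^2\le 4nN/t .
\end{equation}

Let $H_m=\sum_{k\ge1}A_k\otimes X_k^{[m]}$, where $X_k^{[m]}$ is the leading $m\times m$ submatrix of $X_k$. Let $\E_m$ and $\PP_m$ refer to conditioning on these submatrices. We regard $G_m(Z)=(H_m-Z)^{-1}$ as an $m\times m$ array of $n\times n$ blocks. For such an array write $\langle G\rangle=N^{-1}\sum_{i\le m}G_{ii}$, and set
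\[
g_m(Z)=\langle G_m(Z)\rangle,\qquad K_m(Z)=-Z-S(g_m(Z)),\qquad \Phi_m(Z)=\ld(H_m-Z),
\]
with $g_0=0$ and $\Phi_0=0$. The derivatives in a direction $B$ are
\[
\partial_B\Phi_m=-N\tr(g_mB),\qquad \partial_Bg_m=\langle G_mBG_m\rangle .
\]

The random counterpart of $Z_m^\circ$ is given by the recurrence
\begin{equation}\label{rec}
Z_0=-M^{-1},\qquad Z_{m+1}=Z_m+\Delta_m,\qquad \Delta_m=-\frac1NS(K_m^{-1}).
\end{equation}
Here and below, $g_m$ and $K_m$ without an argument are evaluated at $Z_m$. With $\rho=1/(100d)$, call the index $m$ \emph{good} if
\begin{equation}\label{good}
\|Z_m-Z_m^\circ\|_{D_m}\le\rho,\qquad \|g_m-\alpha_mM\|_P\le\rho .
\end{equation}
The index $0$ is good. The recurrence is stopped at the first index which is not.

\begin{proposition}\label{P2}
Let $m\le N$ be good, and let $\|Z-Z_m\|_{D_m}\le2\rho$. Then
\begin{gather}
\|g_m(Z)-\alpha_mM\|_P\le10\rho,\qquad \|K_m(Z)-M^{-1}\|_P\le\tfrac12,\label{ball1}\\
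\|\wt G_m(Z)\|_{\HS}^2\le CN/\sigma_m,\qquad \|\wt G_m(Z)\|\le2/t .\label{ball2}
\end{gather}
In particular $K_m(Z)$, $\wt K_m(Z)$ and their inverses have norm at most $2$.
\end{proposition}

\begin{proof}
Write $D=D_m$ and $G=G_m(Z)$. We have $\im Z\ge D/2$, so $\|D^{1/2}GD^{1/2}\|\le2$. The identity $G(\im Z)G^*=G^*(\im Z)G=\im G$ gives
\begin{equation}\label{ward}
\langle GDG^*\rangle\le2\im g_m(Z),\qquad \langle G^*DG\rangle\le2\im g_m(Z).
\end{equation}
Let $e=\|g_m(Z)-g_m\|_P$, and note that $\|\im g_m\|_P\le2$. Apply the Cauchy-Schwarz inequality and \eqref{ward} to $g_m(Z)-g_m=\langle G\,(Z-Z_m)\,G_m(Z_m)\rangle$. The result is
\[
e\le4\rho\,\|\im g_m(Z)\|_P^{1/2}\|\im g_m\|_P^{1/2}\le4\rho(2+e).
\]
Hence $e\le9\rho$, which gives the first bound in \eqref{ball1}. The second follows from $D\le P$ and
\[
K_m(Z)-M^{-1}=-(Z-Z_m^\circ)-S\big(g_m(Z)-\alpha_mM\big).
\]
By \eqref{D} and \eqref{ward},
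\[
\|\wt G\|_{\HS}^2=N\tr\big(P^{-1}\langle GPG^*\rangle\big)\le\frac{2N}{\sigma_m}\tr\big(P^{-1}\im g_m(Z)\big)\le \frac{CN}{\sigma_m}.
\]
Finally $\|\wt G\|\le2\|P^{-1/2}D^{-1/2}\|\,\|D^{-1/2}P^{1/2}\|\le2(t\sigma_m)^{-1/2}\le2/t$.
\end{proof}

For a good index $m$ it follows that
\begin{equation}\label{step}
\|\wt\Delta_m\|\le\frac{2d}N,\qquad \|\Delta_m\|_{D_m}\le(t\sigma_m)^{-1/2}\|\wt\Delta_m\|\le\frac{2d}{Nt}\le\rho ,
\end{equation}
provided $\Lambda$ is large. In particular $\im Z_{m+1}>0$, so the recurrence is well defined.

\subsection{Adding one row}
Let $m<N$ be good. For $\|Z-Z_m\|_{D_m}\le\rho$ consider the analytic function
\[
\zeta(Z)=\Phi_{m+1}(Z+\Delta_m)-\Phi_m(Z)+N\tr\big(g_m(Z)\Delta_m\big)-\ld K_m(Z),
\]
and put
\begin{equation}\label{noise}
\zeta_m=\zeta(Z_m),\qquad \Gamma_m=g_{m+1}-g_m-\frac1NK_m^{-1}.
\end{equation}
At $Z=Z_m$, the derivative of the last two terms of $\zeta$ in the direction $B$ is
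\[
N\tr\big((\partial_Bg_m)\Delta_m\big)+\tr\big(K_m^{-1}B\big)+\tr\big(S(K_m^{-1})\,\partial_Bg_m\big).
\]
The first and third terms cancel, and this is the reason for the choice \eqref{rec}. Thus
\begin{equation}\label{grad}
\partial_B\zeta(Z_m)=-N\tr(B\Gamma_m),
\end{equation}
and both quantities in \eqref{noise} can be estimated together.

\begin{proposition}\label{P3}
Let $m<N$ be good. There is an event $\mathcal E_m$, determined by the submatrices of size $m+1$, with $\PP_m(\mathcal E_m^c)\le Ce^{-cNt}$ and the following property. If $\eta=\zeta_m\mathbf 1_{\mathcal E_m}$, or if $\eta=N\tr(B\Gamma_m)\mathbf 1_{\mathcal E_m}$ for a fixed $B$ with $\|B\|_{D_m}\le1$, then
\begin{equation}\label{eta}
|\eta|\le C,\qquad |\E_m\eta|+\E_m|\eta|^2\le\frac C{N-m}.
\end{equation}
\end{proposition}

\begin{proof}
Drop the index $m$ from $\Delta,\sigma,G,K$. Let $W=\sum_{k\ge1}A_k\otimes w_k$, where $w_k=(X_k(i,m+1))_{i\le m}$. By \eqref{ass}, $\E_mW^*G(Z)W=S(g_m(Z))$. The Schur complement of $H_m-Z$ in $H_{m+1}-Z$ is therefore $K(Z)+\varepsilon(Z)$, where
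\[
\varepsilon(Z)=\sum_{k\ge1}A_kX_k(m+1,m+1)-\big(W^*G(Z)W-\E_mW^*G(Z)W\big).
\]
With $Z'=Z+\Delta$ we obtain $\zeta=\zeta^{(1)}+\zeta^{(2)}+\zeta^{(3)}$, where
\begin{align*}
\zeta^{(1)}&=\Phi_m(Z')-\Phi_m(Z)+N\tr(g_m(Z)\Delta),\\
\zeta^{(2)}&=\ld K(Z')-\ld K(Z),\\
\zeta^{(3)}&=\ld\big(K(Z')+\varepsilon(Z')\big)-\ld K(Z').
\end{align*}

Proposition \ref{P2} applies on the segment from $Z$ to $Z'$. Conjugating by $P^{1/2}$ under the traces, and using \eqref{ball2} and \eqref{step}, we have there
\begin{align*}
|\partial_\Delta^2\Phi_m|&=|\Tr(G\Delta G\Delta)|\le\frac C{N\sigma},\\
|\partial_\Delta\ld K|&=\big|\tr\big(K^{-1}(\Delta+S\langle G\Delta G\rangle)\big)\big|\le\frac C{N\sigma}.
\end{align*}
So $\zeta^{(1)}$ and $\zeta^{(2)}$ are $O(1/(N\sigma))$ on the ball of radius $\rho$. By Cauchy's estimate the same is true of their derivatives at $Z_m$, in any direction with $\|B\|_{D_m}\le1$.

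For $\zeta^{(3)}$, evaluate everything at $Z'=Z_{m+1}$, which does not depend on the new row. By Cauchy's estimate $\|\partial_B\wt K\|\le C$, and $\partial_B\wt G$ obeys \eqref{ball2} up to a constant factor. The diagonal entries $X_k(m+1,m+1)$ contribute to $\wt\varepsilon$ a centred subgaussian term of size $N^{-1/2}$. Apart from this, each entry of $\wt\varepsilon$ or $\partial_B\wt\varepsilon$ is a sum of $d^2$ centred forms
\[
\mathcal Q=\sum_{i,j\le m}Q_{ij}\big(u_iv_j-\E u_iv_j\big),\qquad \|Q\|_{\HS}^2\le\frac C{N\sigma},\quad \|Q\|\le\frac C{Nt}.
\]
Here the pairs $(u_i,v_i)$ are independent, centred and subgaussian, and the bounds on $Q$ use $\|\wt A_k\|\le1$. The Hanson-Wright inequality \cite{RV} states that
\[
\PP(|\mathcal Q|>x)\le C\exp\big(-c\min(x^2/\|Q\|_{\HS}^2,\ x/\|Q\|)\big).
\]
(Its proof, by Bernstein's inequality on the diagonal and decoupling off it, allows any dependence within a pair.)

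Let $e$ be the larger of $\|\wt\varepsilon\|$ and $\sup\{\|\partial_B\wt\varepsilon\|:\|B\|_{D_m}\le1\}$. By linearity the supremum is controlled by $n^2$ directions. As $\sigma\ge t$, we get
\[
\E_me^2\le\frac C{N\sigma},\qquad \PP_m(e>\tfrac14)\le Ce^{-cNt}.
\]
Take $\mathcal E_m=\{e\le\frac14\}$. For $0\le\theta\le1$ the matrix $K+\theta\varepsilon$ has negative imaginary part, and on $\mathcal E_m$ we have $\|(\wt K+\theta\wt\varepsilon)^{-1}\|\le4$. Hence on $\mathcal E_m$
\begin{align*}
\zeta^{(3)}&=\tr(K^{-1}\varepsilon)+O(e^2),\\
\partial_B\zeta^{(3)}&=\tr\big(K^{-1}\partial_B\varepsilon-K^{-1}\varepsilon K^{-1}\partial_BK\big)+O(e^2).
\end{align*}
In each line the trace has conditional mean zero and is $O(e)$. Its conditional mean over $\mathcal E_m$ is thus $O(\E_me\mathbf 1_{e>1/4})=O(\E_me^2)$. In view of \eqref{grad} and $N\sigma\ge N-m\ge1$, this proves \eqref{eta}.
\end{proof}

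\subsection{Summation of the errors}
Take any sequence $\eta_0,\eta_1,\dots$ of variables as in Proposition \ref{P3}, set equal to zero from the first index which is not good. By \eqref{eta}, $\E_j\exp(\pm\re\eta_j)\le\exp(C/(N-j))$, and likewise for the imaginary parts. Since $\sum_j(N-j)^{-1}\le1+\log N$, Markov's inequality shows that for each $m$
\begin{equation}\label{markov}
\PP\Big(\Big|\sum_{j<m}\eta_j\Big|>C\ell\Big)\le4e^{-3\ell}.
\end{equation}

We apply this to $\sum_{j<m}\zeta_j$ and to the matrices
\[
\Xi_m=\sum_{j<m}\Gamma_j,\qquad R_m=\frac1N\sum_{j<m}\Xi_j=\sum_{j<m}\frac{m-1-j}N\,\Gamma_j .
\]
With $e_{ab}$ the matrix units, the test matrices used at step $j$ are
\[
D_m^{1/2}e_{ab}D_m^{1/2}\qquad\text{and}\qquad \frac{m-1-j}NP^{1/2}e_{ab}P^{1/2}.
\]
They satisfy $\|B\|_{D_j}\le1$, because $D_m\le D_j$ and $(1-\alpha_j)P\le D_j$. There are at most $(2n^2+1)N$ sums in all. If $\Lambda$ is large, the probability that some $\mathcal E_j$ fails is at most $CNe^{-c\Lambda\ell}\le Ce^{-2\ell}$. So outside an event of probability $Ce^{-2\ell}$ we have
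\begin{equation}\label{sums}
\Big|\sum_{j<m}\zeta_j\Big|\le C\ell,\qquad \|\Xi_m\|_{D_m^{-1}}\le\frac{C\ell}N,\qquad \|R_m\|_{P^{-1}}\le\frac{C\ell}N
\end{equation}
for every $m\le N$ such that $0,\dots,m-1$ are good. The rest of the argument is deterministic, and assumes \eqref{sums}.

We first show by induction that all indices are good. Suppose that $0,\dots,m-1$ are. Put $\delta_j=(\ell/N)\|D_j^{-1}\|$, which increases with $j$. By \eqref{D}, \eqref{Dsum} and \eqref{sums}, for $j\le m$,
\begin{equation}\label{Xi}
\|\Xi_j\|\le C\delta_j,\qquad \|\Xi_j\|_P\le\frac{C\ell}{Nt}=\frac C\Lambda,\qquad \sum_{i<N}\delta_i^2\le\frac{C\ell^2}{Nt}\le C\ell .
\end{equation}
From \eqref{rec} and \eqref{noise} we see that $K_{j+1}-K_j=-S(\Gamma_j)$, and so $K_j=M^{-1}-S(\Xi_j)$. For $j<m$ this gives
\begin{equation}\label{Kinv}
K_j^{-1}-M=K_j^{-1}S(\Xi_j)M=MS(\Xi_j)M+O(\delta_j^2),
\end{equation}
the error being in operator norm. With $U_m=N^{-1}\sum_{j<m}(K_j^{-1}-M)$, summing \eqref{rec} and \eqref{noise} gives
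\begin{equation}\label{dev}
Z_m-Z_m^\circ=-S(U_m),\qquad g_m-\alpha_mM=U_m+\Xi_m .
\end{equation}

By the second form in \eqref{Kinv}, $U_m=MS(R_m)M+O(\ell/N)$. Recall that $M$ is unitary and commutes with $P\le I$. Then \eqref{sums} and \eqref{D} imply
\begin{equation}\label{dZ}
\|Z_m-Z_m^\circ\|_{P^{-1}}\le\frac{C\ell}N,\qquad \|Z_m-Z_m^\circ\|_{D_m}\le\frac{C\ell}{Nt}=\frac C\Lambda .
\end{equation}
By the first form in \eqref{Kinv}, $\|K_j^{-1}-M\|_P\le\|\wt K_j^{-1}\|\,\|S(\Xi_j)\|_P\le C/\Lambda$, and similarly $\|K_j^{-1}-M\|\le C\delta_j$. Therefore
\begin{equation}\label{dg}
\|g_m-\alpha_mM\|_P\le C/\Lambda,\qquad \|g_m-\alpha_mM\|\le C\delta_m .
\end{equation}
We now fix $\Lambda$ so large that the earlier requirements hold and $C/\Lambda\le\rho$ in \eqref{dZ} and \eqref{dg}. Then $m$ is good, and the induction is complete.

Next we compare $\Phi_m(Z_m)$ with
\[
\psi_m=m\big(\ld M^{-1}-\tr(Z_mM)-n\big)-\frac{m^2}{2N}\tr\big(MS(M)\big).
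\]
By the definition of $\zeta_m$,
\[
\Phi_{m+1}(Z_{m+1})-\Phi_m(Z_m)=\zeta_m+\ld K_m+\tr\big(g_mS(K_m^{-1})\big).
\]
On the other hand, \eqref{rec} and $Z_m=-K_m-S(g_m)$ give
\begin{multline*}
\psi_{m+1}-\psi_m=\ld M^{-1}+\tr(K_mM)-n+\tr\big(g_mS(M)\big)\\+\alpha_m\tr\big(MS(K_m^{-1}-M)\big)+O(1/N).
\end{multline*}
The difference of the two increments is
\begin{multline*}
\zeta_m+\big[\ld K_m-\ld M^{-1}-\tr\big(M(K_m-M^{-1})\big)\big]\\+\tr\big((g_m-\alpha_mM)S(K_m^{-1}-M)\big)+O(1/N).
\end{multline*}
The square bracket is a Taylor remainder, of size $O(\delta_m^2)$. The trace which follows it is $O(\delta_m^2)$ by \eqref{Kinv} and \eqref{dg}. Summing over $m$ with the help of \eqref{sums} and \eqref{Xi}, and then using \eqref{MDE} and \eqref{phi}, we find
\[
\Phi_N(Z_N)=\psi_N+O(\ell)=N\varphi(Z_N^\circ)-N\tr\big(M(Z_N-Z_N^\circ)\big)+O(\ell).
\]

It remains to move from $Z_N$ to $Z_N^\circ$. On the segment between them $\|g_N(Z)-M\|_P\le1$, by Proposition \ref{P2}. Together with \eqref{dZ} this shows that $N\tr((g_N(Z)-M)(Z_N-Z_N^\circ))=O(\ell)$ there. Integrating $d\Phi_N=-N\tr(g_N\,dZ)$ along the segment, we conclude that
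\begin{equation}\label{end}
\Phi_N(Z_N^\circ)=N\varphi(Z_N^\circ)+O(\ell),\qquad \|g_N(Z_N^\circ)-M\|_P\le1 .
\end{equation}

\subsection{Inertia}
Let $b_1,\dots,b_{nN}$ be the eigenvalues of $Y^{-1/2}L(X)Y^{-1/2}$. By Sylvester's law, $n_-(L(X))$ of them are negative. Since $H_N-Z_N^\circ=L(X)-iY$,
\[
\sum_j\arg(b_j-i)=\im\Phi_N(Z_N^\circ),\qquad \sum_j\frac1{b_j-i}=N\tr\big(Yg_N(Z_N^\circ)\big).
\]
The corresponding integrals for $Y^{-1/2}L(\s)Y^{-1/2}$ are $\im\varphi(Z_N^\circ)$ and $\tr(YM)$. For real $b$, with the argument taken in $(-\pi,0)$, one has
\[
\Big|\pi\mathbf 1_{b<0}+\arg(b-i)+\re\frac1{b-i}\Big|\le\frac C{1+b^2}=C\im\frac1{b-i}.
\]
It follows that
\begin{multline*}
\big|n_-(L(X))-N\nu_-(L)\big|\le\big|\Phi_N(Z_N^\circ)-N\varphi(Z_N^\circ)\big|\\+CN\big|\tr\big(Y(g_N(Z_N^\circ)-M)\big)\big|+CN\tr(YP).
\end{multline*}
By \eqref{normal} and \eqref{end} the right hand side is at most $C(\ell+Nt)\le C\ell$.

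Our two provisional assumptions are easily removed. If $t>1/2$, the left hand side is trivially at most $nN\le2n\Lambda\ell$. Condition \eqref{logint} holds for $L+u$ for almost every real $u$, since a logarithmic potential is locally integrable on the line. As $u\downarrow0$ we have $n_-(L(X)+u)\to n_-(L(X))$ and $\nu_-(L+u)\to\nu_-(L)$. The constants do not depend on the pencil, so Fatou's lemma gives the following result.

\begin{proposition}\label{P4}
There is $C=C(n,d,\kappa)$ such that for every Hermitian pencil $L$ of size $n$ and every $\ell\ge\log N$,
\[
\PP\big(|n_-(L(X))-N\nu_-(L)|>C\ell\big)\le Ce^{-2\ell}.
\]
\end{proposition}

\subsection{Polynomials and rational functions}
Consider an $n_0\times n_0$ Schur complement of a Hermitian pencil of size $n$,
\begin{equation}\label{real}
f=f_0-b^*Q^{-1}b,\qquad L=\begin{pmatrix}f_0&b^*\\ b&Q\end{pmatrix},
\end{equation}
where $Q(\s)$ is injective. Every self-adjoint matrix of polynomials has this form, with $Q^{-1}$ itself polynomial and with $n$ bounded in terms of $n_0$, $d$ and the degree. Every self-adjoint expression built from sums, products and inverses, and defined at $\s$, also has this form, with $Q$ invertible wherever the expression is defined. For these standard facts see \cite{HMS}. Let $\mu_f$ be the law of $f(\s)$ with respect to $n_0^{-1}\tr\otimes\tau$, and let $\lambda_1\le\dots\le\lambda_{n_0N}$ be the eigenvalues of $f(X)$.

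\begin{theorem}\label{T1}
Assume \eqref{ass}, and let $f$ be as in \eqref{real}. There is $C=C(n,d,\kappa)$ such that for all $N\ge2$ and $\ell\ge\log N$ the following holds outside an event of probability $Ce^{-\ell}$. If $Q(X)$ is invertible, which for a polynomial is always the case, then
\begin{equation}\label{T1eq}
\sup_{E\in\mathbb R}\Big|\#\{j:\lambda_j\le E\}-n_0N\mu_f((-\infty,E])\Big|\le C\ell .
\end{equation}
\end{theorem}

\begin{proof}
Let $L_E$ be the pencil obtained by replacing $f_0$ with $f_0-E$. It is congruent to $(f-E)\oplus Q$, so
\begin{align*}
\#\{j:\lambda_j<E\}&=n_-(L_E(X))-n_-(Q(X)),\\ n_0\,\mu_f((-\infty,E))&=\nu_-(L_E)-\nu_-(Q).
\end{align*}
In the second line the congruence is by an invertible operator affiliated with a finite von Neumann algebra. Sylvester's law still applies, because such an operator preserves the dimension of subspaces. Applying Proposition \ref{P4} to $\pm L_E$ and $\pm Q$, we control the number of eigenvalues in both $(-\infty,E)$ and $(-\infty,E]$, for any fixed $E$.

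Now define the quantiles
\[
\gamma_u=\inf\{E: n_0N\mu_f((-\infty,E])\ge u\},
\]
and take a union bound over $E=\gamma_j$, $1\le j<n_0N$. This costs a factor $n_0N\le ne^{\ell}$. Each open interval left by these points has $\mu_f$-measure at most $1/(n_0N)$, so \eqref{T1eq} follows by monotonicity.
\end{proof}

Inverting the counting function, and integrating by parts, gives the more familiar forms of rigidity and of the local law. We note that $\gamma_u=-\infty$ for $u\le0$ and $\gamma_u=+\infty$ for $u>n_0N$.

\begin{corollary}\label{C1}
Whenever \eqref{T1eq} holds, we have $\gamma_{j-C\ell}\le\lambda_j\le\gamma_{j+C\ell}$ for all $j$. Furthermore, for all $z$ with $\im z>0$,
\[
\bigg|\frac1{n_0N}\sum_j\frac1{\lambda_j-z}-\int\frac{d\mu_f(x)}{x-z}\bigg|\le\frac{\pi C\ell}{N\im z}.
\]
\end{corollary}

\begin{remark}
With $\ell$ a multiple of $\log N$, the error in \eqref{T1eq} is $O(\log N)$ outside an event whose probability is any prescribed negative power of $N$. By \cite{CFLW} this order cannot be improved, already for one GUE matrix.
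\end{remark}

\begin{remark}
The coefficients of $f$ may depend on $N$ in any way. Thus the theorem holds uniformly through phase transitions, such as the closing of a gap or the collision of a soft edge with a hard edge. Being a bound on the counting function, it does not by itself exclude $O(\log N)$ outliers.
\end{remark}

\section{Some special cases}\label{S4}
In this section $V_0,V_1,\dots$ are independent $N\times N$ matrices with independent, centred, uniformly subgaussian entries of variance $1/N$, real or complex. Suppose that a fixed polynomial $f$ has limiting density $W_{p,r}$ with $r<p$. Integrate \eqref{hard} to find the small quantiles, and apply Corollary \ref{C1} with $\ell=2\log N$ together with the Borel-Cantelli lemma. Almost surely, for every sequence $j=j(N)$ with $j/\log N\to\infty$ and $j/N\to0$,
\begin{equation}\label{quant}
\lambda_j\sim\bigg(\frac{\pi r}{p\sin(\pi r/p)}\,\frac j{n_0N}\bigg)^{p/r}.
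\end{equation}
The identifications of the limiting densities used below can all be found in \cite{FL}.

\subsection{$p=s+1$, $r=1$}
For the product $V_1\cdots V_s$, and equally for the power $V_1^s$, the empirical distribution of the squared singular values is within Kolmogorov distance $O(N^{-1}\log N)$ of the Fuss-Catalan distribution. In the range of \eqref{quant}, the $j$-th smallest of them is asymptotic to
\begin{equation}\label{FC}
\bigg(\frac{\pi j}{(s+1)N\sin(\pi/(s+1))}\bigg)^{s+1}.
\end{equation}

\subsection{$p=2s+3$, $r=2$}
The squared singular values of $(V_0+aI)V_1\cdots V_s$ have limiting density $W_{2s+3,2}$ at the critical value $a=1$ of the source. So \eqref{quant} holds with exponent $s+3/2$. The bound \eqref{T1eq} holds with the same constant for all $a\in\C$, and hence also throughout the critical window around $a=1$.

\subsection{Products involving inverses}
Let $s,q\ge1$, and consider the matrix $V_1\cdots V_s(V_{s+1}\cdots V_{s+q})^{-1}$ on the event that the inverse exists. The limiting density of its squared singular values behaves like $W_{s+1,1}$ at the origin, and like $\pi^{-1}\sin(\pi/(q+1))\,x^{-1-1/(q+1)}$ at infinity. Theorem \ref{T1} does not require compact support. Hence \eqref{FC} holds whatever the value of $q$. In the same range of $j$, the $j$-th largest squared singular value is asymptotic to
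\[
\bigg(\frac{(q+1)N\sin(\pi/(q+1))}{\pi j}\bigg)^{q+1}.
\]

\begin{remark}
The disordered boson model and the Gaussian ensemble with two sources, which are discussed in \cite{FL}, are $2\times2$ matrices of polynomials in their $N\times N$ blocks. Theorem \ref{T1} therefore applies to them. The Bures model contains a Haar unitary matrix and is not covered.
\end{remark}

\section{Non-Hermitian polynomials}\label{S5}
Let $f$ now be any non-constant scalar polynomial. Theorem \ref{T1} controls the singular values of $f(X)-z$, uniformly in $z\in\C$. To pass to the characteristic polynomial we also need a lower bound for the smallest of them, valid at every $z$. For this we assume, in addition to \eqref{ass}, that
\begin{equation}\label{dens}
\text{$\xi_{ij}$ has a density bounded by $\kappa$, on $\C^d$ if $i<j$ and on $\mathbb R^d$ if $i=j$.}
\end{equation}
GUE and complex Ginibre matrices are examples.

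The strategy for the lower bound is not new. Net arguments for linearizations go back to \cite{CGH}. The reduction to irreducible factors, and the idea of controlling the inverse by its traces against the coefficients, appear in the work of Han \cite{Ha1,Ha2}; see also \cite{CKMYZ}. We give a proof because we need uniformity in the coefficients.

Pencils are no longer assumed Hermitian, and $N$ is taken sufficiently large. We work on the event $\Omega$ that all $|\xi_{ij}|\le N$. Its complement has probability at most $e^{-2N}$, and on $\Omega$ we have $\|X_k\|\le N^2$.

\subsection{Rectangular pencils}
For a pencil $T$ with coefficients $T_0,\dots,T_d:\C^{n_1}\to\C^{n_2}$, set
\[
\chi(T)=\min_{E,F}\ \max_{0\le k\le d}\|\Pi_{F^\perp}T_k\Pi_E\| .
\]
Here $\Pi$ denotes orthogonal projection, and the minimum is over subspaces with $E\ne0$ and $\dim F\le\dim E$.

\begin{proposition}\label{P5}
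For each $a\ge1$ there is $C$, depending also on $n_1,n_2,d,\kappa$, with the following property. If $\|T_k\|\le a$ for all $k$ and $\chi(T)\ge N^{-a}$, then with probability at least $1-e^{-N}$ we have $\|T(X)v\|\ge N^{-C}\|v\|$ for all $v$.
\end{proposition}

\begin{proof}
View a unit vector $v$ as an $n_1\times N$ matrix, with columns $v_i$ and singular values $\omega_1\ge\dots\ge\omega_{n_1}$. Exponents $1=b_1<b_2<\dots<b_{n_1+1}=C$ will be chosen successively. Let $m$ be the largest index with $\omega_m\ge N^{-b_m}$, and write $\delta=N^{-b_m}$, $\epsilon=N^{-b_{m+1}}$. Then $v$ is within $O(\epsilon)$ of the set $\mathcal V_m$ of matrices of rank $m$, Hilbert-Schmidt norm at most $1$, and $\omega_m\ge\delta$. This set contains an $\epsilon$-net with at most $(C_0/\epsilon)^{2m(N+n_1)}$ points. It suffices to show that, with high probability, no point $v$ of the net has $\|T(X)v\|\le N^3\epsilon$.

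Fix $v\in\mathcal V_m$, with column space $E$. We have
\[
(T(X)v)_i=T_0v_i+\sum_{k\ge1}T_k\sum_jX_k(i,j)v_j .
\]
Let $\theta$ be the $(m+1)$-th singular value, or zero if there is none, of the map $E^d\to\C^{n_2}$, $(e_k)\mapsto\sum_{k\ge1}T_ke_k$. There is a subspace $F$ of dimension at most $m$ with $\|\Pi_{F^\perp}T_k\Pi_E\|\le\theta$ for $k\ge1$.

Suppose first that $\theta\le\delta N^{-a-3}$. The hypothesis on $\chi$ then forces $\|\Pi_{F^\perp}T_0\Pi_E\|\ge N^{-a}$. So on $\Omega$
\[
\|T(X)v\|\ge\delta N^{-a}-d\theta N^2>N^3\epsilon ,
\]
once $b_{m+1}$ is large.

Suppose instead that $\theta>\delta N^{-a-3}$. By the Cauchy-Binet formula there is a set $J$ of $m$ columns of $v$ whose least singular value is at least $\delta^mN^{-m/2}$. Condition on all entries other than the blocks $(X_k(i,j))_{k\ge1,\,j\in J}$, $i\notin J$, and their conjugates. These blocks are independent. For $i\notin J$ the vector $(T(X)v)_i$ is a complex affine function of the $i$-th block alone, and its linear part has $m+1$ singular values at least $\theta\delta^mN^{-m/2}$. By \eqref{dens}, the probability that $\Omega$ holds and $\|T(X)v\|\le N^3\epsilon$ is at most $(N^{C_1}\epsilon^{2(m+1)})^{N-m}$. Here $C_1$ depends on $b_m$ but not on $b_{m+1}$. Multiplying by the size of the net leaves at most $(N^{C_1+1}\epsilon)^N$, which is below $e^{-2N}$ for $b_{m+1}$ large.
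\end{proof}

\subsection{Square pencils}
A pair of subspaces $(E,F)$ is \emph{invariant} for an $n\times n$ pencil $L$ if $A_kE\subset F$ for $0\le k\le d$. The pencil is \emph{full} if every invariant pair has $\dim F\ge\dim E$. It is \emph{reducible} if some invariant pair has $0<\dim E=\dim F<n$. We use three known facts.
\begin{enumerate}
\item[(i)] Direct sums of full pencils are full. If $L$ is full and not reducible, the invariant pairs of equal dimension for $L\otimes I_n$ are those with $E=F=\C^n\otimes E'$. This is Schur's lemma for stable representations of the Kronecker quiver \cite{Ki}.
\item[(ii)] If $L$ is full and $N\ge n$, then $\det L$ does not vanish identically on $d$-tuples of $N\times N$ matrices \cite{DM}. Hermitian tuples are Zariski dense, so under \eqref{dens} the matrix $L(X)$ is almost surely invertible.
\item[(iii)] Let $u_1,u_2$ be continuous semialgebraic functions on a compact semialgebraic set, such that $u_1$ vanishes wherever $u_2$ does. Then $|u_1|^C\le C|u_2|$ for some $C$. This is the \L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR}.
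\end{enumerate}

\begin{proposition}\label{P6}
For all $a,D\ge1$ there is $C=C(a,D,n,d,\kappa)$ with the following property. If $\|A_k\|\le a$ for all $k$, and $L$ has distance at least $N^{-a}$ from the pencils which are not full, then
\[
\PP\big(\|L(X)^{-1}\|>N^C\big)\le N^{-D}\qquad\text{for }N\ge C .
\]
\end{proposition}

\begin{proof}
We use induction on $n$. Let $\mathcal Z$ be the set of reducible pencils if $n\ge2$, and the set of constant pencils if $n=1$. It is closed and semialgebraic, and it contains the pencils which are not full.

Consider first $L'\in\mathcal Z$ within distance $N^{-a-1}$ of $L$. If $n=1$, it is a constant of modulus at least $N^{-a-1}$. If $n\ge2$, it is block triangular in suitable orthonormal bases, and its two diagonal blocks satisfy the hypotheses with $a+1$ in place of $a$. In both cases there is $C_1\ge a$ such that, with probability at least $1-N^{-D}$, the event $\Omega$ holds and $\|L'(X)^{-1}\|\le N^{C_1}$. If $\operatorname{dist}(L,\mathcal Z)\le N^{-C_1-3}$, the result follows from a Neumann series.

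Now let $L\notin\mathcal Z$. The ranges of $A_1,\dots,A_d$ then span $\C^n$. Indeed, a nonzero row vector $u$ annihilating them would give the invariant pair $(\ker uA_0,\ker u)$, and would place $L$ in $\mathcal Z$. Define a rectangular pencil $T$, acting on $n\times n$ matrices $B$, by
\[
T_0B=\big(A_0B,\ (\tr A_kB)_{k\ge1}\big),\qquad T_kB=(A_kB,0)\quad(k\ge1).
\]
We claim that $\chi(T)>0$. Suppose that all $T_k$ map $E$ into $F$, where $\dim F\le\dim E$. By (i), $E$ is a left ideal of matrices and $F$ is the graph of a linear map $\lambda:E\to\C^d$. This map vanishes on $\sum_{k\ge1}A_kE=E$. Hence $\tr(A_kB)=0$ for all $B\in E$ and $k\ge1$. As $E$ is a left ideal, $BA_k=0$ for $k\ge1$, so $B=0$. This proves the claim.

By (iii), in the remaining case $\operatorname{dist}(L,\mathcal Z)>N^{-C_1-3}$ we have $\chi(T)\ge N^{-C_2}$, and Proposition \ref{P5} applies to $T$.

Let $G=L(X)^{-1}$. As a function of the real or imaginary part of a single entry $X_k(i,j)$, the determinant of $L(X)$ is a polynomial of degree at most $2n$. Its logarithmic derivative can exceed $R$ in modulus only within distance $2n/R$ of a zero. By \eqref{dens}, this happens on $\Omega$ with probability at most $N^{C_3}/R$. These logarithmic derivatives are, up to a unimodular factor, $\tr(A_kG_{ij})\pm\tr(A_kG_{ji})$ for $i<j$, and $\tr(A_kG_{ii})$. So with probability at least $1-N^{-D-1}$ we have $|\tr(A_kG_{ij})|\le N^{C_4}$ for all $i,j$ and $k\ge1$.

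For fixed $j$ take $v_i=G_{ij}$. Then
\[
(T(X)v)_i=\big(\delta_{ij}I_n,\ (\tr A_kG_{ij})_{k\ge1}\big),
\]
and Proposition \ref{P5} bounds $\|v\|$ by a power of $N$. This holds for every $j$, which completes the proof.
\end{proof}

\subsection{The characteristic polynomial}
Let $\nu_z$ be the law of $|f(\s)-z|$. The Brown measure $\beta_f$ is the compactly supported probability measure on $\C$ determined by
\[
\int\log|w-z|\,d\beta_f(w)=\int\log x\,d\nu_z(x),\qquad z\in\C .
\]

\begin{theorem}\label{T2}
Assume \eqref{ass} and \eqref{dens}. Let $f$ be a non-constant polynomial, let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $f(X)$, and let $R,D\ge1$. There is $C=C(f,R,D,\kappa)$ such that for $N\ge C$ the following hold.

For each $|z|\le R$, with probability at least $1-N^{-D}$,
\begin{equation}\label{T2a}
\Big|\log|\det(f(X)-z)|-N\int\log|w-z|\,d\beta_f(w)\Big|\le C\log^2N .
\end{equation}

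For each $C^2$ function $h$ supported in $|z|\le R$, with probability at least $1-N^{-D}$,
\begin{equation}\label{T2b}
\Big|\sum_jh(\lambda_j)-N\int h\,d\beta_f\Big|\le C\log^2N\,\|\nabla^2h\|_{L^1}+N^{-D}\|\nabla^2h\|_{L^2},
\end{equation}
where $\nabla^2$ is the Laplacian.
\end{theorem}

\begin{proof}
The standard linearization gives a pencil $L_z$, affine in $z$, which is equivalent to $(f-z)\oplus I$ by invertible polynomial matrices, and whose inverse has $(f-z)^{-1}$ as a corner. A nonzero polynomial in $\s$ has trivial kernel \cite{SS}. Hence $L_z(\s)$ is injective, and $L_z$ is full for every $z$. By compactness, Proposition \ref{P6} applies uniformly in $|z|\le R$. So with probability at least $1-N^{-D-1}$ all singular values of $f(X)-z$ lie in $[N^{-C_1},N^{C_1}]$.

Apply Theorem \ref{T1} to $(f-z)^*(f-z)$. With probability at least $1-N^{-D-1}$, the counting function of these singular values differs from that of $N\nu_z$ by at most $C\log N$. The two statements together imply the deterministic bound $\nu_z([0,N^{-C_1}))\le CN^{-1}\log N$. Taking $X$ to consist of GUE matrices, a bound of this form holds for every large $N$. Therefore $\nu_z([0,x])\le Cx^c$, uniformly in $|z|\le R$.

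Choose $C_2\ge C_1$ so large that truncating $\log x$ at the levels $\pm C_2\log N$ changes $N\int\log x\,d\nu_z$ by at most $1$. The truncation does not affect the singular values of $f(X)-z$, and the truncated function has total variation $2C_2\log N$. Integration by parts now gives \eqref{T2a}.

Let $u(z)$ be the difference inside the absolute value in \eqref{T2a}. The difference in \eqref{T2b} equals $(2\pi)^{-1}\int u\,\nabla^2h$. Use \eqref{T2a} with $3D+6$ in place of $D$, together with Fubini's theorem and Markov's inequality. With probability at least $1-\frac12N^{-D}$, the set of $|z|\le R$ where $|u|>C\log^2N$ has area at most $N^{-2D-4}$. On $\Omega$ the $L^2$ norm of $u$ over $|z|\le R$ is at most $CN\log N$. The Cauchy-Schwarz inequality on the exceptional set gives \eqref{T2b}.
\end{proof}

\begin{remark}
For $h(z)=h_0((z-z_0)/\delta)$ the norm $\|\nabla^2h\|_{L^1}$ does not depend on $\delta$. The error in \eqref{T2b} is then $O(\log^2N)$, at any point $z_0$ and on any scale $\delta\ge N^{-D}$. Where $\beta_f$ has a positive density this is informative for $\delta\gg N^{-1/2}\log N$, within a logarithm of the eigenvalue spacing. We do not claim that the exponent $2$ is optimal.
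\end{remark}

\begin{remark}
Unlike Theorem \ref{T1}, the estimate \eqref{T2a} can fail for real entries. The commutator of two real symmetric matrices is antisymmetric, and so is singular whenever $N$ is odd.
\end{remark}

\end{document}
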